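\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ini}{\operatorname{in}}

\title{Generic unions of zero-dimensional schemes of bounded length}
\author{Claude}
\date{Autonomous unpublished manuscript}

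\begin{document}

\keywords{zero-dimensional schemes, maximal rank, Hilbert function, resolutions}
\subjclass{14C20, 13D40, 13D02, 14J60}

\begin{abstract}
In this paper we extend the asymptotic vanishing theorem of Alexander and
Hirschowitz from fat points to arbitrary zero-dimensional schemes. On a smooth
projective variety of dimension at least two, a general union of local schemes
of prescribed isomorphism types and bounded length has maximal rank in every
large degree. In characteristic zero the types are arbitrary. In characteristic
$p$ we exclude the ideals generated by $p$-th powers, and we show that on
$\pr^n$ each of these is a true exception. The theorem also holds with
coefficients in a slope stable vector bundle. As an application, we find the
graded Betti numbers of all such unions of large degree in $\pr^n$.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem of interpolation is to count the conditions that a
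zero-dimensional scheme in general position imposes on the forms of a given
degree. The aim of this paper is to solve this problem in large degree when the
components of the scheme have bounded length, but are otherwise of any
prescribed shape.

Let $k$ be an algebraically closed field of characteristic $p\geq 0$, let $X$
be a smooth projective variety of dimension $n\geq 2$, and let $L$ be an ample
line bundle. For a vector bundle $E$, write $E(d)=E\otimes L^d$. A
zero-dimensional scheme $Z\subseteq X$ has {\it maximal rank} for $E(d)$ if
\[H^0(X,E(d))\longrightarrow H^0(Z,E(d)|_Z)\]
is injective or surjective. Each component of $Z$ is given in local coordinates
by an ideal of $k[[x_1,\ldots,x_n]]$, which we call its {\it type}. A {\it
general union} of given types is obtained by choosing the points and the local
coordinates generally. When $p>0$, an ideal generated by $p$-th powers will be
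called a {\it Frobenius type}.

Two theorems form the background to our work. Alexander and Hirschowitz
\cite{AH} proved that if $E$ is a line bundle, then general unions of fat points
of bounded multiplicity have maximal rank for $E(d)$ when $d$ is large.
Hirschowitz and Simpson \cite{HS} proved the same for reduced points and the
bundles $\Omega^i_{\pr^n}$. This gives the Minimal Resolution Conjecture of
Lorenzini \cite{Lo} for a large number of points. Without a lower bound on the
number of points that conjecture is false \cite{EPSW}.

It is natural to ask whether fat points can be replaced by arbitrary schemes.
Such schemes appear as soon as one imposes tangencies, infinitely near points,
or singularities that are not ordinary (see the survey \cite{GLS}). The exact
answers in the literature concern special types. Ciliberto and Miranda \cite{CM}
treated curvilinear schemes in characteristic zero, Brambilla and Ottaviani
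\cite{BO} treated subschemes of double points, and Ro\'e \cite{Ro} treated the
schemes of plane curve singularities of multiplicity two. For arbitrary types in
the plane, Shustin \cite{Sh} gave a vanishing criterion that is within a
constant factor of the expected one. For resolutions of non-reduced schemes,
see Id\`a's work \cite{Id} on double points in the plane. We answer the question
for all types and in all characteristics.

\begin{theorem}\label{intro}
Fix an integer $m\geq 1$.
\begin{enumerate}
\item[(a)] \emph{[Theorem \ref{main}]} Let $E$ be a slope stable vector bundle
on $X$, for example a line bundle. There is an integer $d_0=d_0(X,L,E,m)$ such
that, for $d\geq d_0$, every general union of non-Frobenius types of length at
most $m$ has maximal rank for $E(d)$.
\item[(b)] \emph{[Theorem \ref{sharp}]} Let $I$ be a Frobenius type. For every
large $d$ there is an $s$ such that no union of $s$ schemes of type $I$ in
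$\pr^n$ has maximal rank for $\cO(d)$.
\item[(c)] \emph{[Theorem \ref{resolution}]} A general union in $\pr^n$ of
sufficiently many non-Frobenius types of length at most $m$ has the Hilbert
function and the graded Betti numbers predicted by the Minimal Resolution
Conjecture for its degree.
\end{enumerate}
\end{theorem}

\noindent
The bound $d_0$ depends neither on the number of components nor on their types,
which may vary in moduli. We do not compute it. Our proof does not use the
Horace method, or the results of \cite{AH,HS}.

Section 2 contains the notation. In Section 3 we estimate the number of
conditions that one general component imposes on an arbitrary linear system. In
Section 4 we deduce that maximal rank can fail only if the number of conditions
is within a constant of the number of sections. The remaining cases are settled
in Section 5. There we let a bounded group of components collide, and we
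differentiate with respect to their positions. A failure of maximal rank then
produces a section of a direct sum of copies of $E(d)$ that satisfies more
conditions than Section 4 allows. Section 6 contains the applications to
$\pr^n$.

\section{Preliminaries and notation}

This section makes the notion of a general union precise, and records the
consequence of stability that we need. Let $\cO=k[[x_1,\ldots,x_n]]$, with
maximal ideal $\m$ and partial derivatives $\partial_1,\ldots,\partial_n$.

\begin{definition}
A {\it type} is a proper ideal $I\subseteq\cO$ whose {\it length}
$\ell(I)=\dim_k\cO/I$ is finite. It is {\it admissible} if it is not a Frobenius
type. We set
\[I'=I+\partial_1I+\cdots+\partial_nI.\]
\end{definition}

\begin{lemma}\label{derived}
The subspace $I'$ is an ideal, and its formation commutes with automorphisms of
$\cO$. Moreover, $I'\neq I$ if and only if $I$ is admissible.
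\end{lemma}

\begin{proof}
The first sentence follows from the Leibniz rule and the chain rule. If $p=0$,
an element of $I$ of least order has a derivative of smaller order, so
$I'\neq I$. Let $p>0$. If $I$ is generated by $p$-th powers, then $I'=I$.
Conversely, suppose that $I'=I$, and write $f\in I$ as
$\sum x^\alpha f_\alpha^p$ with $0\leq\alpha_i<p$. If $\alpha$ is maximal with
$f_\alpha\neq0$, then $\partial^\alpha f=\alpha!\,f_\alpha^p$ lies in $I$.
Subtracting $x^\alpha f_\alpha^p$ and repeating, we find that every
$f_\alpha^p$ lies in $I$.
\end{proof}

Thus a scheme $Y$ of admissible type $I$ has a well defined, possibly empty,
subscheme $Y'\subsetneq Y$ given by $I'$.

\begin{example}
Since $n\geq2$, the type $\m^m$ of a fat point is always admissible, because
$\partial_2(x_1^{m-1}x_2)\notin\m^m$. If $p=0$, then $(mP)'=(m-1)P$. In this
case, comparing $Y$ with $Y'$ is the comparison by which separators of fat
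points are defined in \cite{GMV}. The plane type $I=(y^2,x^2y,x^4)$ is also
admissible. Here $I'=(y,x^2)$ if $p\neq2$, while $I'$ is the Frobenius type
$(x^2,y^2)$ if $p=2$.
\end{example}

Recall that $E$ is {\it slope stable} if $\mu(A)<\mu(E)$ for all subsheaves $A$
with $0<\rk A<\rk E$, where $\mu(A)=c_1(A)\cdot L^{n-1}/\rk A$.

\begin{convention}\label{convention}
We fix $X$ and $L$ as in the introduction, a slope stable vector bundle $E$ of
rank $r$, and an integer $m\geq1$. We set
\[\lambda=\binom{m+n-1}{n},\qquad
h(d)=\frac{h^0(E(d))}{r}=\frac{(L^n)}{n!}\,d^n+O(d^{n-1}).\]
Until the end of Section 5, all types are admissible and contain $\m^m$. This
includes the admissible types of length at most $m$, and it forces
$\ell(I)\leq\lambda$. The phrase ``for $d\gg0$'' refers to a bound that depends
only on $X,L,E,m$ and on the integers fixed in the statement. It never depends
on a choice of types or of a space of sections.
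\end{convention}

Let $\cF$ be the variety of pairs $\xi=(P,\varphi)$, where $P\in X$ and
$\varphi:\cO/\m^m\to\cO_{X,P}/\m_P^m$ is an isomorphism of $k$-algebras. It is
a principal bundle over $X$ with connected structure group, so it is
irreducible. A type $I$ and a point $\xi$ determine a subscheme of $X$ supported
at $P$. A list $\bI=(I_1,\ldots,I_s)$ has {\it degree} $\sum\ell(I_i)$, and a
{\it general union of types} $\bI$ is the scheme $Z=Z_1\cup\cdots\cup Z_s$ given
by a general point of $\cF^s$.

If $V$ is a space of sections of a vector bundle, then $V(Z)$ is the subspace of
sections that vanish on $Z$. We say that $Z$ {\it imposes independent
conditions} on $V$ if the restriction map from $V$ to $Z$ is surjective. The
rank of this map is largest at a general point of $\cF^s$, even among points
with values in an extension field of $k$.

\begin{lemma}\label{subsheaves}
Fix $t\geq1$ and $b\geq0$. For $d\gg0$, every saturated subsheaf
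$A\subseteq E\otimes k^t$ that is not of the form $E\otimes B$, with $B$ a
subspace of $k^t$, satisfies
\[h^0(A(d))\leq(\rk A)(h(d)-b).\]
\end{lemma}

\begin{proof}
We first show that $\mu(A)<\mu(E)$. Let $A_j\subseteq E$ be the image in the
$j$-th factor of the part of $A$ whose first $j-1$ coordinates vanish. The $A_j$
are the quotients of a filtration of $A$. Hence $\mu(A)\leq\mu(E)$, and equality
forces each nonzero $A_j$ to equal $E$ outside a set of codimension two. In that
case the projection of $A$ to the factors with $A_j\neq0$ is an isomorphism
outside codimension two. Its inverse, viewed as a map to $E\otimes k^t$, extends
over $X$. It is given by a constant matrix because $\operatorname{End}E=k$.
Since $A$ is saturated, we get $A=E\otimes B$, which was excluded.

By Riemann--Roch, $(\rk A)h(d)-h^0(A(d))$ therefore tends to infinity for each
single $A$. To make this uniform, fix the rank of $A$. Write
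$\bigoplus_{d\geq0}H^0(E(d))\otimes k^t$ as a quotient of a finite free module
over a positively graded polynomial ring. To $A$ attach the initial module of
the preimage of $\bigoplus_{d\geq0} H^0(A(d))$. Maclagan \cite{Ma} proved that
every antichain of monomial ideals in a polynomial ring is finite. The same
holds for monomial submodules, as one sees by treating the basis vectors as new
variables. So our collection of initial modules has finitely many maximal
members, and every member lies in one of them. It suffices to take $d$ large
enough for these finitely many sheaves.
\end{proof}

\section{The conditions imposed by one general component}

Here we show that a linear system either behaves like the full space of
sections of a subbundle, or receives more than its proportional share of
conditions from every admissible type.

Fix $t\geq1$, and put $\cE=E(d)\otimes k^t$ and $\nu=rt$. Let $K=k(X)$, and let
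$\cE_K$ be the space of rational sections of $\cE$. For a finite dimensional
$k$-subspace $U\subseteq\cE_K$, let $\rk U$ be the dimension of its $K$-span. Let
$\rho_I(U)$ be the rank of the restriction of $U$ to a general scheme of type
$I$. Then
\[\rho_I(U)\leq(\rk U)\,\ell(I).\]

Suppose that $p>0$, and fix a power $q\geq m$ of $p$. An element of $K^q$ is
constant modulo $\m_P^m$ at a general point $P$. So $\rho_I(U)$ depends only on
the $K^q$-span of $U$, and $\rho_I(M)$ makes sense for every $K^q$-subspace $M$
of $\cE_K$. Note that $[K:K^q]=q^n$. The proof of the next lemma uses
Hamidoune's method of atoms, in the form for field extensions due to Bachoc,
Serra, and Z\'emor \cite{BSZ}.

\begin{lemma}\label{atoms}
Let $p>0$. If a $K^q$-subspace $M\subseteq\cE_K$ is not a $K$-subspace, then
\[\rho_I(M)>q^{-n}\ell(I)\dim_{K^q}M.\]
\end{lemma}

\begin{proof}
Let $\sigma(M)$ be the left side minus the right side. Then
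\[\sigma(M_1+M_2)+\sigma(M_1\cap M_2)\leq\sigma(M_1)+\sigma(M_2),\]
and $\sigma(uM)=\sigma(M)$ for $u\in K^*$. Call $M$ {\it tight} if it minimizes
$\sigma$. Sums, intersections, and $K^*$-multiples of tight spaces are tight. So
the largest tight space is a $K$-subspace. As $\sigma$ vanishes on all
$K$-subspaces, its minimum is zero. We must show that every tight space is a
$K$-subspace.

If $M$ is tight and is not a $K$-subspace, then $0\neq M\cap Kv\neq Kv$ for some
$v\in M$. Identify $Kv$ with $K$. Let $K_0\subsetneq K$ be a nonzero tight space
of least dimension, scaled so that $1\in K_0$. For $0\neq u\in K_0$, the tight
space $K_0\cap u^{-1}K_0$ contains $1$, so it equals $K_0$. Hence $K_0$ is a
subfield. Since $K/K_0$ is purely inseparable, there is a field
$K_1\supseteq K_0$ with $[K:K_1]=p$. It is a sum of multiples of $K_0$, so it is
tight. That is,
\begin{equation}\label{tight}
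\rho_I(K_1)=\ell(I)/p.
\end{equation}

Choose a $p$-basis $y_2,\ldots,y_n$ of $K_1$ over $K^p$, and an element
$y_1\in K\setminus K_1$. Then $y_1,\ldots,y_n$ is a $p$-basis of $K$, so the
functions $x_i=y_i-y_i(P)$ are local coordinates at a general point $P$. The
field $K_1$ is spanned over $K^q$ by the monomials $y^\alpha$ with
$p\mid\alpha_1$. Its image modulo $\m_P^m$ is therefore the image of the ring
$\cO_1=k[[x_1^p,x_2,\ldots,x_n]]$.

Now (\ref{tight}) says that $\varphi(I)\cap\cO_1$ has colength $\ell(I)/p$ in
$\cO_1$, for a general automorphism $\varphi$ of $\cO/\m^m$. Since $\cO$ is free
of rank $p$ over $\cO_1$, this ideal generates an ideal of $\cO$ of colength
$\ell(I)$, which must be $\varphi(I)$. Thus
$\partial_1\varphi(I)\subseteq\varphi(I)$. This is a closed condition on
$\varphi$, so it holds for all $\varphi$. Taking permutations of the variables
gives $I'=I$, contrary to Lemma \ref{derived}.
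\end{proof}

\begin{theorem}\label{dichotomy}
Fix $t\geq1$. There is an $\varepsilon>0$ such that, for $d\gg0$, every subspace
$U\subseteq H^0(\cE)$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $\rho_I(U)=(\rk U)\,\ell(I)$ for all types $I$;
\item[(b)] $\rho_I(U)\geq\left(\dfrac{\dim U}{h(d)}+\varepsilon\right)\ell(I)$
for all types $I$.
\end{enumerate}
\end{theorem}

\begin{proof}
For every large $e$ there is an injection
$E\otimes k^t\to(L^e)^{\oplus\nu}$, and it is generically an isomorphism. We use
it to view $U$ as a subspace of $H^0(L^{d+e})^{\oplus\nu}$.

Suppose first that $p>0$. Let $M$ be the $K^q$-span of $U$, and let
$w=\dim_{K^q}M$. If $M$ is a $K$-subspace, then (a) holds. Otherwise Lemma
\ref{atoms} gives $q^n\rho_I(U)\geq w\ell(I)+1$, so
\begin{equation}\label{rhop}
\rho_I(U)\geq q^{-n}(w+1/\lambda)\,\ell(I).
\end{equation}
Choose $e$, from a fixed set of $q$ consecutive values, so that $d+e=qd'$. Let
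$\phi$ be the $q$-th power Frobenius map of $X$, and fix an injection
$\phi_*\cO_X^{\oplus\nu}\to(L^{e'})^{\oplus\nu q^n}$. By the projection formula,
$U$ embeds semilinearly in $H^0(L^{d'+e'})^{\oplus\nu q^n}$, and its image
generates a subsheaf of rank $w$. The projection to some $w$ of the factors is
injective on that subsheaf. Hence
\[\dim U\leq w\,h^0(L^{d'+e'})=wq^{-n}h(d)+O(d^{n-1}).\]
Together with (\ref{rhop}), this gives (b) with $\varepsilon=1/(2\lambda q^n)$.

Now let $p=0$. Trivialize $L$ on an open set that has \'etale coordinates, so
that $U\subseteq K^\nu$. Order the pairs $(\alpha,j)$, with
$\alpha\in\mathbb{N}^n$ and $1\leq j\leq\nu$, first by a graded monomial order
on $\alpha$ and then by $j$. Form the matrix with entries $\partial^\alpha u_j$,
whose rows are indexed by a basis of $U$ and whose columns are indexed by these
pairs. Let $\Gamma_j$ be the set of $\alpha$ such that the column $(\alpha,j)$
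is not a $K$-linear combination of earlier columns. The pairs $(\alpha,j)$ with
$\alpha\in\Gamma_j$ are exactly the lowest terms of the Taylor series of the
nonzero elements of $U$ at a general point. Thus
\[\textstyle\sum_j|\Gamma_j|=\dim U,\qquad
|\{j~|~0\in\Gamma_j\}|=\rk U.\]
Differentiating a relation among columns shows that each $\Gamma_j$ is closed
under decreasing the entries of $\alpha$.

Each $\alpha\in\Gamma_j$ is the lowest exponent of a section of $L^{d+e}$. So
$|\Gamma_j|\leq h(d)+O(d^{n-1})$, and $|\alpha|=O(d)$ by B\'ezout's theorem. Call
$j$ {\it thick} if $\Gamma_j$ contains every $\beta$ with $|\beta|<m$. If $j$ is
not thick, then each $\alpha\in\Gamma_j$ has an entry less than $m$, and so
$|\Gamma_j|=O(d^{n-1})$. If $w$ is the number of thick indices, we get
\begin{equation}\label{dim0}
\dim U\leq w\,h(d)+O(d^{n-1}).
\end{equation}

Let $D$ be the set of exponents that are not lowest exponents of elements of
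$I$. It has $\ell(I)$ elements, all of degree less than $m$, and it contains
$0$. Sections with distinct lowest terms $(\alpha,j)$, where $\alpha\in D$, are
linearly independent modulo $I$. Therefore
\[\rho_I(U)\geq\textstyle\sum_j|\Gamma_j\cap D|\geq w\,\ell(I)+(\rk U-w).\]
If $w=\rk U$, then (a) holds. Otherwise $\rho_I(U)\geq(w+1/\lambda)\ell(I)$, and
(\ref{dim0}) gives (b) with $\varepsilon=1/(2\lambda)$.
\end{proof}

\begin{corollary}\label{excess}
Fix $t\geq1$ and $b\geq0$, and let $d\gg0$. Let $(I_1,\ldots,I_s)$ have degree
$z$, with $z\geq h(d)-b$. Suppose that $U\subseteq H^0(\cE)$ satisfies
$\dim U>\sum_i\rho_{I_i}(U)$. Then there is a nonzero subspace $B\subseteq k^t$
such that
\[U\subseteq H^0(E(d))\otimes B\quad\mbox{and}\quad
\rho_I(U)=r(\dim B)\,\ell(I)~\mbox{ for all types $I$.}\]
\end{corollary}

\begin{proof}
We have $\dim U\leq\nu h(d)$. In case (b) of Theorem \ref{dichotomy} we would get
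\[\textstyle\sum_i\rho_{I_i}(U)\geq\dim U-\nu b+\varepsilon(h(d)-b)\geq\dim U.\]
So case (a) holds, and $\dim U>(\rk U)(h(d)-b)$. Let $A(d)$ be the saturation of
the subsheaf generated by $U$. By Lemma \ref{subsheaves}, $A=E\otimes B$ for
some $B$.
\end{proof}

\section{Maximal rank up to a bounded error}

We now pass from one component to many. The idea is that a linear system whose
jets are unchanged by the removal of any one component has jets that do not move
with the components. This adapts the stationarity argument for secant varieties
used by {\AA}dlandsvik \cite{Ad} and by Blomenhofer and Casarotti \cite{BC}.

We keep the notation $\cE=E(d)\otimes k^t$ and $\nu=rt$. Let $\cJ$ be the generic
fiber of the bundle of principal parts of order $m-1$ of $\cE$. It is a
$K$-vector space of dimension $\nu\lambda$. Every section $F$ has a jet
$j(F)\in\cJ$, and we let $J(U)$ be the $K$-span of $j(U)$. The dimension of
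$J(U)$ is the dimension of the image of $U$ in $\cE/\m_P^m\cE$ for general $P$.
In particular, it is lower semicontinuous in $U$, and
\begin{equation}\label{samejets}
U_1\subseteq U_2,~~J(U_1)=J(U_2)\quad\Longrightarrow\quad
\rho_I(U_1)=\rho_I(U_2)~\mbox{ for all $I$.}
\end{equation}

\begin{definition}
Fix a subspace $V\subseteq H^0(\cE)$. For a list $\bI$, set
$\delta(\bI)=\dim_KJ(V(Z))$, where $Z$ is a general union of types $\bI$. The
list is {\it stationary} for $V$ if deleting any one of its members leaves
$\delta$ unchanged.
\end{definition}

Observe that $0\leq\delta\leq\nu\lambda$, and that deleting a member cannot
decrease $\delta$.

\begin{lemma}\label{stationary}
If $\bI=(I_1,\ldots,I_s)$ is stationary for $V$, then there is a subspace
$U\subseteq V$ such that a general union $Z$ of types $\bI$ satisfies
\[J(V(Z))=J(U)\quad\mbox{and}\quad
\dim V(Z)=\dim U-\textstyle\sum_i\rho_{I_i}(U).\]
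\end{lemma}

\begin{proof}
On a dense open set $\Omega\subseteq\cF^s$ we have
$J(V(Z))=J(V(Z\setminus Z_i))$ for all $i$. So two points of $\Omega$ that
differ in only one coordinate give the same space $J(V(Z))$. For a general pair
$(\xi,\xi')$, all of the points
$(\xi_1,\ldots,\xi_i,\xi'_{i+1},\ldots,\xi'_s)$ lie in $\Omega$. Hence $J(V(Z))$
equals a fixed subspace $J_0\subseteq\cJ$ for general $Z$.

Let $U=\{F\in V~|~j(F)\in J_0\}$. Then $V(Z)=U(Z)$ and $J(U)=J_0$. The space
$U(Z_1\cup\cdots\cup Z_{i-1})$ lies between $U(Z)$ and $U$, so its jets also span
$J_0$. By (\ref{samejets}), a general $Z_i$ imposes exactly $\rho_{I_i}(U)$
conditions on it. Summing over $i$ gives the formula.
\end{proof}

Set $C(\nu)=3\nu^2\lambda^2$. It is essential for Section 5 that this constant
does not depend on the integer $b$ below.

\begin{theorem}\label{approx}
Fix $t\geq1$ and $b\geq0$, and let $d\gg0$. Let $V\subseteq H^0(\cE)$, let $\bI$
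be a list of degree $z$, and let $Z$ be a general union of types $\bI$.
\begin{enumerate}
\item[(a)] Suppose that $z\geq h(d)-b$, and that every nonzero $B\subseteq k^t$
satisfies
\[\dim\big(V\cap(H^0(E(d))\otimes B)\big)\leq r(\dim B)z-C(\nu).\]
Then $V(Z)=0$.
\item[(b)] Suppose that $t=1$, that $V$ has codimension at most $b$, and that
$rz\leq\dim V-C(r)$. Then $Z$ imposes independent conditions on $V$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) As long as the list is not stationary, delete a member whose deletion
increases $\delta$. After at most $\nu\lambda$ steps we reach a stationary list
of degree $z^-\geq z-\nu\lambda^2$. Let $Z^-\subseteq Z$ be the corresponding
union, and take $U$ from Lemma \ref{stationary}. If $V(Z^-)\neq0$, then
Corollary \ref{excess}, with $b+\nu\lambda^2$ in place of $b$, gives a nonzero
$B$ with $U\subseteq H^0(E(d))\otimes B$ and
\[0<\dim U-r(\dim B)z^-\leq r(\dim B)(z-z^-)-C(\nu)\leq\nu^2\lambda^2-C(\nu).\]
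This is absurd, so $V(Z)\subseteq V(Z^-)=0$.

(b) After adding reduced points, we may assume that $z\geq h(d)-b-C(r)-1$. Let
$\bI_j$ be $\bI$ followed by $j$ copies of $\m^m$. For some $j\leq r\lambda$ we
have $\delta(\bI_j)=\delta(\bI_{j+1})$. We claim that $\bI_{j+1}$ is stationary.
Deleting one of its members gives, up to order, the list $\bI_j$ with at most one
type replaced by $\m^m$. Such a replacement enlarges the scheme, so it cannot
increase $\delta$. The new value of $\delta$ thus lies between
$\delta(\bI_{j+1})$ and $\delta(\bI_j)$, which proves the claim.

Let $Z^+\supseteq Z$ be a general union of types $\bI_{j+1}$. Then
\[\dim V(Z^+)\geq C(r)-r(r\lambda+1)\lambda>0.\]
By Lemma \ref{stationary} and Corollary \ref{excess}, $J(V(Z^+))=J(U)$ for a
space $U$ with $\rho_{\m^m}(U)=r\lambda$. That is, $J(V(Z^+))=\cJ$. The jets of
the larger space $V(Z_1\cup\cdots\cup Z_{i-1})$ then also span $\cJ$, so a general
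$Z_i$ imposes independent conditions on it. As this holds for every $i$, we are
done.
\end{proof}

\section{Lowering components and the maximal rank theorem}

It remains to remove the constant from Theorem \ref{approx} when $V$ is the full
space of sections. We prepare for this with two lemmas about a group of
components in $\af^n$. The first describes what happens when some of the
components $Y_i$ are lowered to $Y_i'$.

Let $\cP_a$ be the space of polynomials of degree at most $a$ on $\af^n$, and let
$S_a$ be the space of forms of degree $a$. If $Y=Y_1\cup\cdots\cup Y_s$, then
$\m_i$ denotes the maximal ideal of the support of $Y_i$. A linear functional
$\theta$ on $\cO_Y=\bigoplus\cO_{Y_i}$ has components $\theta_i$.

\begin{lemma}\label{cluster}
Fix integers $\kappa_1\geq c\geq C(1)$ and $g\geq g_0=\kappa_1+c$, and let
$a\gg0$. Every list of degree $\dim\cP_{a-1}+\kappa$, with
$c\leq\kappa\leq\kappa_1$, has at least $g$ members, and a general union
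$Y\subseteq\af^n$ of these types has the following properties.
\begin{enumerate}
\item[(a)] $\cP_{a-1}(Y)=0$.
\item[(b)] If $\theta\neq0$ is a functional on $\cO_Y$ that vanishes on
$\cP_{a-1}$, then $\theta_i$ is nonzero on $I_{Y_i'}/I_{Y_i}$ for more than
$g-g_0$ of the indices $i\leq g$.
\item[(c)] The map $\cP_a(Y)\to\bigoplus_{i\leq g}I_{Y_i}/\m_i^{m+1}$ is
surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of members is at least $\dim\cP_{a-1}/\lambda$, which tends to
infinity. For a set $\Sigma$ of $g_0$ indices $i\leq g$, let $Y^\Sigma$ be
obtained from $Y$ by replacing $Y_i$ with $Y_i'$ for $i\in\Sigma$. Let $Y^+$ be
obtained by replacing $Y_i$ with the fat point defined by $\m_i^{m+1}$ for
$i\leq g$. If $\theta_i$ vanishes on $I_{Y_i'}/I_{Y_i}$ for all $i\in\Sigma$, then
$\theta$ factors through $\cO_{Y^\Sigma}$. So (b) holds if every $Y^\Sigma$
imposes independent conditions on $\cP_{a-1}$. Likewise, (c) holds if $Y^+$
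imposes independent conditions on $\cP_a$.

These conditions and (a) are open, so we may fix disjoint $Y_1,\ldots,Y_g$ and
take the other components general. Let $z$ be the total length of the other
components. For $a\gg0$, the first $g$ components of $Y$, $Y^\Sigma$, or $Y^+$
impose independent conditions on $\cP_{a-1}$, since their total length is
bounded. We apply Theorem \ref{approx}, with $X=\pr^n$, $E=\cO_{\pr^n}$ and
$t=1$, to the space $V$ of polynomials that vanish on these components. Its
codimension is bounded independently of $a$.

For $Y$, in degree $a-1$, we have $\dim V=z-\kappa\leq z-c$. So Theorem
\ref{approx} (a) gives (a). For $Y^\Sigma$, in degree $a-1$, Lemma \ref{derived}
gives $\dim V\geq z-\kappa+g_0\geq z+c$, so Theorem \ref{approx} (b) applies. For
$Y^+$, in degree $a$, we have
\[\dim V\geq z-\kappa+\dim S_a-g\binom{m+n}{n}.\]
Because $n\geq2$, this exceeds $z+c$ for $a\gg0$, and Theorem \ref{approx} (b)
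applies again.
\end{proof}

The second lemma is the familiar collision of a scheme by homotheties. Fix a
point $Q\in X$, regular parameters $x_1,\ldots,x_n$ at $Q$, and a trivialization
of $E(d)$ near $Q$ with fiber $W=k^r$. If a section $F$ vanishes to order at
least $a$ at $Q$, let $\ini F\in S_a\otimes W$ be the part of degree $a$ of its
Taylor series.

\begin{lemma}\label{collision}
Suppose that $U\subseteq H^0(E(d))$ maps onto $E(d)/\m_Q^aE(d)$, with kernel
$U_0$. Let $Y\subseteq\af^n$ be a union of types $\bI$, and consider
\[\Phi:(\cP_{a-1}\otimes W)\oplus U_0\longrightarrow\cO_Y\otimes W,\qquad
(G,F)\longmapsto(G+\ini F)|_Y.\]
Then a general union of types $\bI$ in $X$ imposes at least $\rk\Phi$ conditions
on $U$.
\end{lemma}

\begin{proof}
The substitution $x\mapsto\tau x$ defines a map $\cO_{X,Q}\to\cO_Y[[\tau]]$. As
the $x_i$ are \'etale coordinates near $Q$, it gives a union of types $\bI$ in
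$X$ over the field $k((\tau))$. Take a basis of $U$ made of a basis of $U_0$ and
of lifts of the monomial basis of $\cP_{a-1}\otimes W$. Divide the value
$F(\tau x)$ by $\tau^a$ for a basis element of the first kind, and by $\tau^j$
for a lift of a monomial of degree $j$. The resulting matrix has entries in
$k[[\tau]]$, and at $\tau=0$ it is the matrix of $\Phi$.
\end{proof}

We come to the main result.

\begin{theorem}\label{main}
With Convention \ref{convention}, for $d\gg0$ a general union of any list of
types has maximal rank for $E(d)$.
\end{theorem}

\begin{proof}
Let the list have degree $z$. If $z\leq h(d)$ we must prove surjectivity, and we
may add reduced points until $z=\lfloor h(d)\rfloor$. If $z>h(d)$ we must prove
injectivity, and we may delete members as long as $z\geq h(d)$. So we assume that
$|z-h(d)|\leq\lambda$.

\smallskip\noindent{\it Step 1: splitting the list.} Set
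\[c=C(r),\quad\kappa_1=c+3\lambda,\quad g_0=\kappa_1+c,\quad
g=g_0+r^2\kappa_1^2+C(r^2\kappa_1),\]
and fix $a$ as in Lemma \ref{cluster}. None of these numbers depends on $d$ or on
the list. For $d\gg0$ we can split the list into $\bI_1$ and $\bI_2$, where
$\bI_1$ has degree $\dim\cP_{a-1}+\kappa$ with $c+\lambda\leq\kappa<c+2\lambda$.
The degree $z_2$ of $\bI_2$ differs from $h(d)$ by a bounded amount.

Let $V$ be the space of sections of $E(d)$ that vanish to order at least $a$ at
$Q$. For $d\gg0$ it has codimension $r\dim\cP_{a-1}$, and
$\ini:V\to S_a\otimes W$ is surjective. Since $\dim V-rz_2=r(h(d)-z+\kappa)$, we
have
\begin{equation}\label{window}
c\leq\dim V-rz_2\leq r\kappa_1.
\end{equation}
By Theorem \ref{approx} (b), the unions $Z$ of types $\bI_2$ that avoid $Q$ and
impose independent conditions on $V$ form a dense open family. We consider only
such $Z$. The spaces $V(Z)$ form a vector bundle over this family. Moreover,
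$H^0(E(d))(Z)$ maps onto $E(d)/\m_Q^aE(d)$ with kernel $V(Z)$. By Lemma
\ref{collision}, it is enough to find such a $Z$, and a union $Y\subseteq\af^n$
of types $\bI_1$, for which
\[\Phi_{Y,Z}:(\cP_{a-1}\otimes W)\oplus V(Z)\longrightarrow\cO_Y\otimes W\]
is injective or surjective.

Suppose that there is no such pair. The rank of $\Phi_{Y,Z}$ takes its largest
value on a dense open set of pairs. We can therefore fix a $Y$ that satisfies
Lemma \ref{cluster}, and for which $\Phi_{Y,Z}$ has this largest rank when $Z$ is
general. Let $T$ be the space of functionals on $\cO_Y\otimes W$ that vanish on
$\cP_{a-1}\otimes W$. It has dimension $r\kappa$ by Lemma \ref{cluster} (a), and
it does not depend on $Z$.

\smallskip\noindent{\it Step 2: moving a component.} By Lemma \ref{cluster} (a),
a polynomial in $\cP_a(Y)$ is determined by its part of degree $a$. Choose a
linear map $\pi:S_a\to\cP_a(Y)$ that recovers each such polynomial from that
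part. Then $\pi$ is surjective. We also write $\pi$ for $\pi\otimes1_W$. Define
\[\beta:V\otimes T\longrightarrow k^{gn},\qquad
F\otimes\theta\longmapsto
\big(\theta_i(\partial_j\,\pi(\ini F))\big)_{i\leq g,~j\leq n}.\]
This map does not depend on $Z$ either. Let $\widetilde V=\ker\beta$, a space of
sections of $E(d)\otimes T$. We claim that
\begin{equation}\label{nonzero}
\widetilde V(Z)\neq0\quad\mbox{for general $Z$.}
\end{equation}

Since $\Phi=\Phi_{Y,Z}$ is not injective, there is a nonzero $(G,F)$ in its
kernel. By Lemma \ref{cluster} (a) we have $F\neq0$, and by the choice of $\pi$
we have $G+\ini F=\pi(\ini F)$. Since $\Phi$ is not surjective, there is a nonzero
functional $\theta$ that vanishes on its image. Note that $\theta\in T$.

Translate the component $Y_i$ by $\tau$ in the $j$-th coordinate direction, and
leave the others fixed. Using the translation to identify the targets, we get a
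family of matrices $\Phi+\tau\Psi+\cdots$. Here $\Psi(G,F)$ equals
$\partial_j(G+\ini F)$ on $Y_i$, and equals zero on the other components. No
member of this family has larger rank than $\Phi$. Hence $\Psi$ maps the kernel
of $\Phi$ into the image of $\Phi$; otherwise, in suitable bases, a minor of size
$\rk\Phi+1$ would have a nonzero term linear in $\tau$ (compare Flanders
\cite{Fl}). Applying $\theta$ gives $\theta_i(\partial_j\,\pi(\ini F))=0$ for all
$i$ and $j$. So $F\otimes\theta$ is a nonzero element of $\widetilde V(Z)$, which
proves (\ref{nonzero}).

\smallskip\noindent{\it Step 3: counting conditions.} Let $0\neq\theta\in T$.
The functional $\theta_i\circ\partial_j$ is well defined on
$(I_{Y_i}/\m_i^{m+1})\otimes W$, because
$\partial_j\m_i^{m+1}\subseteq\m_i^m\subseteq I_{Y_i}$. The derivatives of the
elements of $I_{Y_i}$ span $I_{Y_i'}/I_{Y_i}$. Apply Lemma \ref{cluster} (b) to a
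nonzero coordinate of $\theta$. It shows that, for more than $g-g_0$ indices
$i\leq g$, some $\theta_i\circ\partial_j$ is nonzero. By Lemma \ref{cluster} (c),
the map
\[V\longrightarrow\bigoplus_{i\leq g}(I_{Y_i}/\m_i^{m+1})\otimes W,\qquad
F\longmapsto\pi(\ini F)\]
is surjective. Consequently, the map $F\mapsto\beta(F\otimes\theta)$ has rank
greater than $g-g_0$.

Now let $B\subseteq T$ be any nonzero subspace. We have just seen that $\beta$
has rank greater than $g-g_0$ on $V\otimes B$. Using (\ref{window}) and
$\dim T\leq r\kappa_1$, we obtain
\begin{align*}
\dim\big(\widetilde V\cap(H^0(E(d))\otimes B)\big)
&\leq(\dim B)(rz_2+r\kappa_1)-(g-g_0)\\
&\leq r(\dim B)z_2-C(r\dim T).
\end{align*}
The integer $t=\dim T$ takes only finitely many values. So Theorem \ref{approx}
(a) gives $\widetilde V(Z)=0$ for $d\gg0$ and general $Z$. This contradicts
(\ref{nonzero}).
\end{proof}

\begin{remark}
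When $E$ is a line bundle and all types are powers of $\m$, Theorem \ref{main} is
\cite[Theorem 1.1]{AH} for smooth varieties of dimension at least two. The
theorem of \cite{AH} also covers curves and certain singular varieties, which we
have not considered.
\end{remark}

\begin{remark}
Some stability hypothesis is needed. Suppose that $A\subseteq E$ has
$\mu(A)>\mu(E)$. For large $d$ there is an integer $z$ with
$h(d)<z<h^0(A(d))/\rk A$. Then $z$ general reduced points do not have maximal rank
for $E(d)$.
\end{remark}

\section{Application: Hilbert functions and resolutions in $\pr^n$}

We finish by specializing to $X=\pr^n$, with $n\geq2$ and $R=k[x_0,\ldots,x_n]$.
We first check that the Frobenius types had to be excluded. We then compute the
minimal free resolution for all the other types.

\begin{theorem}\label{sharp}
Let $I$ be a Frobenius type. For every large $d$ there is an integer $s$ such
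that no union of $s$ schemes of type $I$ in $\pr^n$ has maximal rank for
$\cO(d)$.
\end{theorem}

\begin{proof}
The ideal $I$ is the Frobenius power $J^{[p]}$ of a type $J$. So any such union
$Z$ is the preimage, under the Frobenius map $\phi$, of a scheme $Z_0$ of degree
$s\,\ell(J)$. Since $\phi$ is finite and flat,
\[H^i(\cI_Z(d))\cong H^i(\cI_{Z_0}\otimes\phi_*\cO(d)).\]
The bundle $\phi_*\cO(d)$ is the direct sum of the line bundles
$\cO((d-|\alpha|)/p)$, where $\alpha\in\{0,\ldots,p-1\}^{n+1}$ and
$|\alpha|\equiv d\pmod p$. Let $e=\lfloor d/p\rfloor$. Because
$(n+1)(p-1)\geq2p-1$, both $\cO(e)$ and $\cO(e-1)$ occur. For large $d$ we can
choose $s$ with
\[\binom{e-1+n}{n}<s\,\ell(J)<\binom{e+n}{n}.\]
Then $H^0(\cI_{Z_0}(e))\neq0$ and $H^1(\cI_{Z_0}(e-1))\neq0$. Hence both
$H^0(\cI_Z(d))$ and $H^1(\cI_Z(d))$ are nonzero.
\end{proof}

Theorems \ref{main} and \ref{sharp} together give a classification.

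\begin{corollary}
Let $I$ be any type. General unions of schemes of type $I$ in $\pr^n$ have
maximal rank in all degrees beyond a bound independent of the number of
components if and only if $I$ is not a Frobenius type.
\end{corollary}

\begin{example}
Let $p=n=2$ and $I=(x^2,y^2)$. A form of degree $2e$ can be written uniquely as
\[G_0^2+x_0x_1G_1^2+x_0x_2G_2^2+x_1x_2G_3^2,\]
and it vanishes on a scheme of type $I$ exactly when all the $G_i$ vanish at its
support. Maximal rank fails because $G_0$ has larger degree than the other
$G_i$. The type $(x^2+y^3,y^4)$, on the other hand, is admissible, although it
degenerates to the Frobenius type $(x^2,y^4)$. Theorem \ref{main} applies to it.
\end{example}

The next lemma is well known (see Umemura \cite{Um}). We recall the argument to
make clear that it holds in every characteristic.

\begin{lemma}\label{omega}
For $0\leq i\leq n$, the bundle $\Omega^i_{\pr^n}$ is slope stable.
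\end{lemma}

\begin{proof}
The stabilizer of a point acts irreducibly on the fiber of $\Omega^i$. So the
only nonzero saturated subsheaf that is invariant under
$\operatorname{PGL}_{n+1}(k)$ is $\Omega^i$ itself. Apply this to the saturation
of the sum of all the stable subsheaves of maximal slope. It follows that
$\Omega^i$ agrees, outside codimension two, with a direct sum of stable sheaves.
Being reflexive, it is a direct sum of stable sheaves. There is only one summand,
since $\operatorname{End}\Omega^i=k$ by \cite{Be}.
\end{proof}

\begin{theorem}\label{resolution}
Fix $m\geq1$. There is an integer $z_0$ with the following property. Let
$Z\subseteq\pr^n$ be a general union of admissible types that contain $\m^m$,
with $z=\deg Z\geq z_0$. Let $d$ be the least integer with $\binom{d+n}{n}>z$, and
set
\[e_i=\binom{d+n}{n-i}\binom{d+i-1}{i}-\binom{n}{i}z\qquad(0\leq i\leq n).\]
Then $\dim_k(R/I_Z)_j=\min\{\binom{j+n}{n},z\}$ for all $j\geq0$, and the minimal
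graded free resolution
$0\to\mathbb{F}_{n-1}\to\cdots\to\mathbb{F}_0\to I_Z\to0$ has
\[\mathbb{F}_i=R(-d-i)^{\max\{e_i,0\}}\oplus R(-d-i-1)^{\max\{-e_{i+1},0\}}.\]
\end{theorem}

\begin{proof}
If $z$ is large, then so is $d$. By Theorem \ref{main} and Lemma \ref{omega}, $Z$
has maximal rank for $\cO(d-1)$ and for each $\Omega^i(d+i)$. In particular,
$(I_Z)_{d-1}=0$ and $H^1(\cI_Z(d))=0$. This gives the Hilbert function, and it
shows that $I_Z$ is $(d+1)$-regular. So we can write
\[\mathbb{F}_i=R(-d-i)^{a_i}\oplus R(-d-i-1)^{b_i},\]
where $a_0=e_0$ and $a_n=0$.

For $1\leq i\leq n$ we have the exact sequence
\[0\to\Omega^i(d+i)\otimes\cI_Z\to\textstyle\bigwedge^iR_1\otimes\cI_Z(d)\to
\Omega^{i-1}(d+i)\otimes\cI_Z\to0.\]
Compute $\operatorname{Tor}^R(I_Z,k)$ with the Koszul complex. Since
$(I_Z)_{d-1}=0$, the kernel and cokernel of the second map on global sections
have dimensions $a_i$ and $b_{i-1}$. Thus
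\[a_i=h^0(\Omega^i(d+i)\otimes\cI_Z)\quad\mbox{and}\quad
b_{i-1}=h^1(\Omega^i(d+i)\otimes\cI_Z).\]
By Bott's formulas, $H^1(\Omega^i(d+i))=0$ and
$h^0(\Omega^i(d+i))=\binom{d+n}{n-i}\binom{d+i-1}{i}$. So $a_i$ and $b_{i-1}$ are
the dimensions of the kernel and cokernel of the restriction of
$H^0(\Omega^i(d+i))$ to $Z$, and $a_i-b_{i-1}=e_i$. By maximal rank, one of the
two is zero.
\end{proof}

\begin{remark}
When all the components are reduced points, Theorem \ref{resolution} is the
theorem of Hirschowitz and Simpson \cite{HS}. In general it says that, for
admissible types of bounded length, the graded Betti numbers of a large general
union depend only on its degree.
\end{remark}

\begin{example}
Let $Z\subseteq\pr^2$ be a general union of $s$ schemes of type
$(y^2,x^2y,x^4)$, so that $\deg Z=6s$. Write $6s=\binom{d+1}{2}+u$ with
$0\leq u\leq d$. Then $(e_0,e_1,e_2)=(d+1-u,\,d-2u,\,-u)$. For large $s$, the
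minimal graded free resolution of $I_Z$ is therefore
\[0\to R(-d-1)^{d-2u}\oplus R(-d-2)^u\to R(-d)^{d+1-u}\to I_Z\to0\]
if $2u\leq d$, and
\[0\to R(-d-2)^u\to R(-d)^{d+1-u}\oplus R(-d-1)^{2u-d}\to I_Z\to0\]
if $2u\geq d$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ad} B. {\AA}dlandsvik, Varieties with an extremal number of degenerate
higher secant varieties. J. Reine Angew. Math. {\bf 392} (1988), 16--26.

\bibitem{AH} J. Alexander, A. Hirschowitz, An asymptotic vanishing theorem for
generic unions of multiple points. Invent. Math. {\bf 140} (2000), 303--325.

\bibitem{BSZ} C. Bachoc, O. Serra, G. Z\'emor, Revisiting Kneser's theorem for
field extensions. Combinatorica {\bf 38} (2018), 759--777.

\bibitem{Be} A. A. Beilinson, Coherent sheaves on $\pr^n$ and problems of linear
algebra. Funct. Anal. Appl. {\bf 12} (1978), 214--216.

\bibitem{BC} A. T. Blomenhofer, A. Casarotti, Nondefectivity of invariant secant
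varieties. Preprint (2023), arXiv:2312.12335.

\bibitem{BO} M. C. Brambilla, G. Ottaviani, On partial polynomial interpolation.
Linear Algebra Appl. {\bf 435} (2011), 1415--1445.

\bibitem{CM} C. Ciliberto, R. Miranda, Interpolation on curvilinear schemes.
J. Algebra {\bf 203} (1998), 677--678.

\bibitem{EPSW} D. Eisenbud, S. Popescu, F.-O. Schreyer, C. Walter, Exterior
algebra methods for the minimal resolution conjecture. Duke Math. J. {\bf 112}
(2002), 379--395.

\bibitem{Fl} H. Flanders, On spaces of linear transformations with bounded rank.
J. London Math. Soc. {\bf 37} (1962), 10--16.

\bibitem{GLS} G.-M. Greuel, C. Lossen, E. Shustin, Equisingular families of
projective curves. In: Global aspects of complex geometry, Springer, 2006;
arXiv:math/0612310.

\bibitem{GMV} E. Guardo, L. Marino, A. Van Tuyl, Separators of fat points in
$\pr^n$. J. Algebra {\bf 324} (2010), 1492--1512.

\bibitem{HS} A. Hirschowitz, C. Simpson, La r\'esolution minimale de l'id\'eal
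d'un arrangement g\'en\'eral d'un grand nombre de points dans $\pr^n$. Invent.
Math. {\bf 126} (1996), 467--503.

\bibitem{Id} M. Id\`a, The minimal free resolution for the first infinitesimal
neighborhoods of $n$ general points in the plane. J. Algebra {\bf 216} (1999),
741--753.

\bibitem{Lo} A. Lorenzini, The minimal resolution conjecture. J. Algebra
{\bf 156} (1993), 5--35.

\bibitem{Ma} D. Maclagan, Antichains of monomial ideals are finite. Proc. Amer.
Math. Soc. {\bf 129} (2001), 1609--1615.

\bibitem{Ro} J. Ro\'e, Maximal rank for planar singularities of multiplicity two.
J. Algebra {\bf 302} (2006), 37--54; arXiv:math/0504457.

\bibitem{Sh} E. Shustin, Analytic order of singular and critical points. Trans.
Amer. Math. Soc. {\bf 356} (2004), 953--985.

\bibitem{Um} H. Umemura, On a theorem of Ramanan. Nagoya Math. J. {\bf 69}
(1978), 131--138.

\end{thebibliography}

\end{document}
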